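# Graded Degenerations of Simple Almost-Graded Lie Algebras of Polynomial Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finitely generated simple complex Lie algebras with an almost grading of polynomial growth are considered. Each of them is shown to be finite-dimensional or dense in a Lie algebra of Cartan type. If the grading is unbounded in both directions, then the homogeneous components have bounded dimension, the algebra is the Krichever–Novikov algebra of a marked compact Riemann surface, and the grading comes from a division of the markings into in-points and out-points. This is an almost-graded form of Kac's conjecture. The proof constructs a degeneration to which Mathieu's classification of graded algebras applies.

## 1. Introduction

The Witt algebra $\mathbb C[z,z^{-1}]\frac{d}{dz}$ has a special place among graded Lie algebras. Kac [8] conjectured, and Mathieu proved, that a graded-simple Lie algebra of polynomial growth is finite-dimensional, a loop algebra, a Cartan algebra or the Witt algebra. The case of components of bounded dimension was settled in [13] and the general case in [14]. In this list, only the Witt algebra is both simple and unbounded in both directions.

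Krichever and Novikov [10] found that the vector fields on a twice punctured Riemann surface of any genus have a decomposition which the bracket respects up to a bounded error. Schlichenmaier extended this to any number of in-points and out-points (see [18]). Such an *almost grading* is enough for triangular decompositions, local central extensions and semi-infinite wedge representations.

In [17] he followed these algebras along degenerations of marked tori. At the cuspidal cubic the error disappears and the Witt algebra is obtained. Fialowski and Schlichenmaier [4] read the same families as global deformations of the Witt algebra, and Wagemann [21] related them to the moduli of curves.

This leads to a converse question. Are the Krichever–Novikov algebras the only simple algebras of their kind, as the Witt algebra is in the graded case?

The closest result known to me is due to Mathieu [15]. He asks whether every simple Lie algebra of linear growth consists of the vector fields on a curve. He proves this when there is a filtration whose graded algebra is Noetherian and has components of dimension at most one in large degrees. Razmyslov [16] describes the simple algebras satisfying the standard identity of degree 5, and Buzaglo and Ingalls [3] study the subalgebras of Krichever–Novikov algebras.

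Here I answer the question for finitely generated algebras of arbitrary polynomial growth. No identity is assumed, and nothing is assumed about the associated graded algebra or about generators of the positive and negative parts.

Section 2 fixes the language and outlines the proof. Section 3 studies the completion of the algebra. In Section 4 the completion is degenerated to a graded algebra, and in Section 5 information is carried back. The curve and its markings are constructed in Section 6, which ends with the main result, Theorem 1.

## 2. The language of almost gradings and an outline of the results

The ground field is $\mathbb C$. An *almost grading* of a Lie algebra $L$ is a decomposition $L=\bigoplus_{n\in\mathbb Z}L_n$ into finite-dimensional spaces such that, for some integer $R\ge1$,
$$[L_i,L_j]\subset L_{[i+j-R,\;i+j+R]}.\tag{2-1}$$
A subscript such as $[a,b]$ or $\le a$ denotes the sum of the components with degrees in that range. The growth is *polynomial* if, for some integer $d\ge 1$,
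$$\dim L_{[-n,n]}\le n^d\qquad(n\ge2).\tag{2-2}$$
I call $L$ *two-sided* if the set of $n$ with $L_n\neq0$ is unbounded above and below.

Throughout, $L$ is simple, finitely generated and almost graded of polynomial growth. After enlarging $R$, the space $V=L_{[-R,R]}$ generates $L$. Enveloping algebras act through the adjoint representation.

Three classical theorems are the main outside ingredients.

**(M)** (Mathieu [14].) Let $S$ be a nonabelian $\mathbb Z$-graded Lie algebra of polynomial growth without nontrivial graded ideals. Then $S$ is one of the following.

1. A finite-dimensional simple algebra or a polynomial Cartan algebra, with a grading bounded on at least one side. Such an algebra is simple and finitely generated, and $S_0$ contains a nonzero ad-diagonalizable element.
2. The Witt algebra, with a nonzero multiple of its usual grading.
3. A loop algebra $\bigoplus_n\mathfrak s_{n\bmod N}\otimes t^n$ with $\deg t\ne0$. Here the $\mathfrak s_j$ are the eigenspaces of an automorphism $\sigma$ of a finite-dimensional simple algebra $\mathfrak s$, with $\sigma^N=1$.

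**(G)** (Grishkov [5]; see also Zel'manov [23].) In characteristic zero, an element $c$ with $(\operatorname{ad}c)^2=0$ generates a locally nilpotent ideal. In particular $L$ has no such element except $0$.

**(C)** (Cartan; see [7, 22].) An infinite-dimensional simple Lie algebra with a proper subalgebra of finite codimension is a dense subalgebra of one of the algebras $W_n,S_n,H_n,K_n$ of formal vector fields.

The main task is to prove that $L$ has a proper subalgebra of finite codimension. Geometrically, this means finding a point of the space on which $L$ acts.

The obvious degeneration keeps only the lowest term in (2-1). It is useless in general, since it becomes abelian when $R$ is increased. A better one will be found by enlarging a filtration of the completion as far as possible.

The difficulty is to show that this process stops, because the dimensions of the $L_n$ are not bounded. Section 3 provides the required finiteness, by a counting argument carried out on infinitely many scales at once. The best filtration then has a graded algebra with a nonabelian minimal ideal, which is identified by (M).

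Once (C) applies, two-sidedness forces the dimensions to be bounded, and the curve can be reconstructed.

## 3. From almost-graded algebras to their completions

In Sections 3 to 5 assume that $L$ is two-sided and that
$$L\text{ has no proper subalgebra of finite codimension.}\tag{3-1}$$
A contradiction will be reached in Proposition 9. Recall that the Nullstellensatz holds for countably generated commutative algebras over $\mathbb C$.

**Proposition 1.** *For every $\rho$ there is an $n$ with the following property. If $\mathbb K\supset\mathbb C$ is a field and $H$ is a proper $\mathbb K$-subalgebra of $L\otimes\mathbb K$, then $L_{[-n,n]}$ spans a space of dimension greater than $\rho$ modulo $H$.*

*In particular, no nonzero $\mathbb C$-linear map $\pi:L\to\mathbb K$ satisfies an identity*
$$\pi([a,b])=\sum_{i=1}^s\alpha_i(a)\beta_i(b)\tag{3-2}$$
*with $\mathbb C$-linear maps $\alpha_i,\beta_i:L\to\mathbb K$.*

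*Proof.* Suppose there is a counterexample for every $n$. An ultraproduct gives a field $\mathbb K$ and a subalgebra $H\subset L\otimes\mathbb K$ of codimension at most $\rho$. It is proper, because none of the counterexamples contains the finite-dimensional space $V$.

Choose $W\subset L$ with $L\otimes\mathbb K=H\oplus(W\otimes\mathbb K)$, and let $p$ be the second projection. The conditions $p|_W=\mathrm{id}$ and $p[x-px,y-py]=0$ are polynomial equations in the countably many matrix entries of $p$. Hence they have a complex solution. Its kernel contradicts (3-1).

If (3-2) holds, the radical of the $\mathbb K$-bilinear form $\pi([\,,])$ is a subalgebra of finite codimension in $L\otimes\mathbb K$. It is proper since $L=[L,L]$. ∎

Fix a homogeneous basis of $L$ ordered by degree. In an *ordered monomial* of $U(L)$ the factors of lowest degree stand on the left. Give an element of $L_j$ the *size* $|j|+R$, and let $U\langle t\rangle$ be the span of the products of total size at most $t$. By (2-1), reordering a product increases neither its size nor its length, and $U\langle t\rangle$ moves degrees by at most $t$.

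For a large integer $K$ put
$$e=d+3,\quad m=K^e,\quad m'=m^e,\quad k=K^{d+1},\quad t=2Kk+4K^2,\quad Z=L_{(-R,K)}.$$
Then $t+K+R<m$. The next proof adapts Joseph's commutator proof of Bernstein's inequality (see [9]).

**Proposition 2.** *For large $K$, every ordered monomial of length $k$ with all factors in $Z$ can be written as $u+z'$, where*
$$u\in U\langle t\rangle,\qquad u\cdot L_{\le-m}\subset L_{\le-m'},$$
*and $z'$ is a combination of ordered monomials of size at most $t$ with fewer than $k$ factors in $Z$.*

*Proof.* Call $u\in U\langle4K^2\rangle$ a *relation* if it has order at most $K$ and $u\cdot L_{\le-m}\subset L_{\le-2m'}$. Regard $Z^*$ as the space of functionals on $L$ which vanish on the other components. I claim that the leading symbols of the relations have no common zero $\chi\ne0$ in $Z^*$.

Suppose $\chi$ is one, and put $\rho=2de^2+1$. The coadjoint stabilizer of $\chi$ is a proper subalgebra. By Proposition 1 there are homogeneous $x_1,\dots,x_\rho\in L_{[-n,n]}$ independent modulo it, where $n$ depends on neither $K$ nor $\chi$. Let $K\ge n+R$. The functionals $\chi([\,\cdot\,,x_j])$ are independent and supported in degrees $[-2K,2K]$. So there are $y_i\in L_{[-2K,2K]}$ with
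$$\chi([y_i,x_j])=\delta_{ij}.\tag{3-3}$$

Consider $P=\sum_{|\alpha|\le K}c_\alpha x_1^{\alpha_1}\cdots x_\rho^{\alpha_\rho}\in U\langle K^2\rangle$. The requirement $P\cdot L_{\le0}\subset L_{\le-3m'}$ concerns only degrees in $[-4m',4m']$. It therefore imposes at most $(4m')^{2d}=4^{2d}K^{\rho-1}$ linear conditions on $\binom{K+\rho}{\rho}$ coefficients. For large $K$ there is a solution $P\ne0$. Let $p(x_1,\dots,x_\rho)$ be its leading symbol.

For $|\beta|\le K$ the element $(\operatorname{ad}y_1)^{\beta_1}\cdots(\operatorname{ad}y_\rho)^{\beta_\rho}P$ has order at most that of $P$. It is a sum of terms $\pm w'Pw''$, where $w'$ and $w''$ have total size at most $3K^2$. Hence it is a relation, and $\chi((\operatorname{ad}y)^\beta p)=0$. Define a formal map $\varphi$ by
$$\varphi_j(\tau)=\chi\big(\exp(\tau_1\operatorname{ad}y_1)\cdots\exp(\tau_\rho\operatorname{ad}y_\rho)\,x_j\big).$$
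We have shown that $p\circ\varphi$ vanishes to order greater than $K$ at $0$. By (3-3), $\varphi$ is a formal coordinate change. So $p$ vanishes to order greater than $K$ at $\varphi(0)$. This is impossible for a nonzero polynomial of degree at most $K$, and the claim follows.

Restricted to $Z^*$, the symbols thus generate an ideal of $\operatorname{Sym}Z$ containing a regular sequence of $\dim Z$ forms of degree $K$. Since $\dim Z\le K^d$, this ideal contains all forms of degree $k$. Express the given monomial in this way, and lift the expression to $u=\sum w_iu_i$, with relations $u_i$ and words $w_i$ in $Z$. Then $u$ has the required properties. The difference between the monomial and $u$ has order at most $k$, and its symbol of order $k$ vanishes on $Z^*$. So it has the form stated for $z'$. ∎

**Proposition 3.** *For large $K$ the space*
$$A_K=\{a\in L_{\le-K^e}\mid [L_{\ge K},a]\subset L_{\ge-K}\}$$
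*is zero.*

*Proof.* The space $L_-=L_{\le-R}$ is a subalgebra which preserves every $L_{\le s}$. Let $M_K$ be the $L_-$-module generated by the spaces $z\cdot A_K$, where $z$ runs over the ordered monomials in $Z$ of length less than $k$. Then $A_K\subset M_K\subset L_{\le0}$. I claim that
$$[V,M_K]\subset M_K+M_m.\tag{3-4}$$

First, for $K\le j\le t$ we have $[L_j,A_K]\subset L_{\le t-m+R}\cap L_{\ge-K}=0$. Hence an ordered monomial of size at most $t$ with fewer than $k$ factors in $Z$ maps $A_K$ into $M_K$.

Second, an element $u$ as in Proposition 2 maps $A_K$ into $A_m$. Indeed, let $a\in A_K$ and $y\in L_{\ge m}$. Then $ua\in L_{\le-m^e}$. Commuting $y$ through $u$ writes $yua$ as a sum of terms $wy'a$ with $w\in U\langle t\rangle$ and $y'\in L_{\ge m-t}\subset L_{\ge K}$. These terms lie in $L_{\ge-K-t}\subset L_{\ge-m}$.

By these two facts and Proposition 2, every word in $Z$ of length at most $k$ maps $A_K$ into $M_K+A_m$. Finally, $V\,U(L_-)\subset U(L_-)L_{\le R}$ and $L_{\le R}\subset L_-+Z$. This proves (3-4).

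Consequently $M_K+M_{K^e}+M_{K^{e^2}}+\cdots$ is an ideal of $L$ contained in $L_{\le0}$. It is zero because $L$ is simple and two-sided. ∎

Let $\widehat L=L_{<0}\oplus\prod_{n\ge0}L_n$. For real $r$ put $F^r=\widehat L_{\ge r+R}$, so that $[F^r,F^s]\subset F^{r+s}$. The $F^r$ are linearly compact and define the topology. A subspace is *bounded* if it lies in some $F^r$, and it is a *lattice* if it is bounded and open. The same notation is used in quotients of $\widehat L$.

**Proposition 4.** *The algebra $\widehat L$ has a largest bounded ideal $B$. It is closed, and $L$ is a dense subalgebra of $\mathfrak g=\widehat L/B$. Moreover:*

(a) *$\mathfrak g$ has no nonzero bounded ideal and no proper open ideal.*

(b) *$\mathfrak g$ has no nonzero abelian ideal.*

(c) *For lattices $P,Q$ of $\mathfrak g$, the space $(Q:P)=\{a\mid[P,a]\subset Q\}$ is a lattice. The dimension of $(F^{-K}:F^K)/F^0$ is bounded by a polynomial in $K$.*

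(d) *$\mathfrak g$ has a minimal nonzero closed ideal.*

*Proof.* The elements of $L$ which commute with $L_{-j}$ for all large $j$ form an ideal. It is zero, since otherwise these $L_{-j}$ would commute with $V$ and be central. It follows that every bounded ideal $B'$ satisfies
$$(B'+\widehat L_{>n+2R})\cap L_{\le n}=0\qquad\text{for all }n.\tag{3-5}$$
Indeed, for $w$ in this intersection, $[L_{-j},w]$ lies in $(B'+\widehat L_{>n-j+R})\cap L_{\le n-j+R}$, which is zero for large $j$.

Taking $n=-2R-1$ bounds the dimension of $B'$ modulo $\widehat L_{\ge0}$ uniformly. So the sum $B$ of all bounded ideals is bounded, and therefore closed. Simplicity gives $L\cap B=0$. An open ideal of $\mathfrak g$ meets $L$ and hence contains it. This proves (a).

For (b), let $J\supsetneq B$ be an ideal with $[J,J]\subset B$. As $J$ is unbounded, there is a nonzero $a\in L_{\le-6R}$ of the form $a_0+a_1$, with $a_0\in\widehat L_{\ge0}$ and $a_1\in J\cap\widehat L_{\ge-n}$ for some $n\ge0$.

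Let $w$ be a Lie monomial in $p$ copies of $a$ and $q$ homogeneous elements of total degree $j$. After expanding $a=a_0+a_1$, the terms with at least two factors $a_1$ lie in $B$. Thus
$$w\in L_{\le j-6Rp+(p+q)R}\cap\big(B+\widehat L_{\ge j-n-(p+q)R}\big).$$
By (3-5), $w=0$ as soon as $2R(2p-q)>n+2R$. Choose a nonzero monomial $c$ for which $2p-q$ has its largest value $h$. The monomial $a$ shows that $h\ge2$. For homogeneous $y$, the monomial $[c,[c,y]]$ has the value $2h-1>h$ and vanishes. This contradicts (G).

For (c), suppose $a\in\widehat L$ satisfies $[\widehat L_{\ge K},a]\subset\widehat L_{\ge-K}$, with $K$ large. Its component in $L_{<0}$ satisfies the same condition. By Proposition 3, this component is determined by its part in $L_{(-K^e,0)}$. So such elements form a space of dimension at most $K^{ed}$ modulo $\widehat L_{\ge0}$. Since $B$ is bounded, (c) follows.

For (d), put $\Lambda=(F^0:F^1)$. Then
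$$\text{an }F^0\text{-stable subspace not contained in }F^0\text{ meets }\Lambda\setminus F^0.\tag{3-6}$$
To see this, choose an element of the subspace in $F^j\setminus F^0$ with the integer $j$ maximal. Along a chain of nonzero closed ideals, the intersections with $\Lambda$ therefore have nonzero images in the finite-dimensional space $\Lambda/F^0$. By linear compactness the chain has nonzero intersection. Zorn's lemma gives (d). ∎

## 4. From the completion to a graded degeneration

Fix a minimal nonzero closed ideal $I$ of $\mathfrak g$. By Proposition 4(b), $[I,I]$ is dense in $I$. The filtration will first be chosen on a bounded interval of indices and then extended. The extension follows Kac's local Lie algebras [8] and Weisfeiler's filtrations [22].

A *letter* is an element of $\mathfrak g$ together with a real weight. Weights are added in monomials and words.

**Proposition 5.** *Let a set of letters be divided into positive letters, of weight $\ge0$, and negative letters, of weight $\le0$. Suppose that the bracket of a positive and a negative letter is a letter whose weight is at least the sum of their weights. Then, without lowering weights:*

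(a) *every Lie monomial is a combination of monomials whose letters all have the same sign;*

(b) *every associative word is a combination of products $u_+u_-$ of a word in positive letters and a word in negative letters.*

*Proof.* For (a) it suffices to treat $[x,w]$, where $w$ is a right-nested monomial of length $l$ in letters of one sign and $x$ has the other sign. I claim that $[x,w]$ is a combination of one-signed monomials of length at most $l$. For $l=1$ this is the hypothesis. For $w=[y,w']$ it follows by induction from
$$[x,[y,w']]=[[x,y],w']+[y,[x,w']].$$
For (b), commute adjacent letters and use induction on the length. ∎

Put $E^r=F^{4Rr}$, so that $V\subset E^{-1/2}$. Consider decreasing families $G=(G^r)_{-1<r\le1}$ of subspaces with
$$E^r\subset G^r\subset E^r+I.\tag{4-1}$$
Regard the elements of $G^r$ as letters of weight $r$. For real $r$, let $H^r$ be the closed span of the Lie monomials of weight at least $r$. Then $H^r\subset E^r+I$. Call $G$ *tame* if some $H^r$ is bounded. The family $E$ itself is tame. Define
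$$\operatorname{vol}G=\int_{-1}^1\dim(G^r/E^1)\,dr.$$

**Proposition 6.** *All tame families lie in one lattice. The volume attains its maximum on a tame family whose jumps are rational.*

*Proof.* Let $a\in(I\cap\Lambda)\setminus F^0$. The space $U(L)a$ is dense in $I$, and $[I,I]\not\subset F^0$. So there are words $u,u'$ in a basis of $V$ with
$$[ua,u'a]\notin F^0.\tag{4-2}$$

The lengths of $u$ and $u'$ can be bounded by a number $\ell$ independent of $a$. Indeed, $I\cap\Lambda$ is a product of at most countably many copies of $\mathbb C$, and the coordinates of $[ua,u'a]\bmod F^0$ are polynomials on it. By the Nullstellensatz, the ideal they generate contains a power of each of the finitely many coordinates of $a\bmod F^0$. Only finitely many pairs $u,u'$ are needed for this.

Let $G$ be tame. The intersection of the $H^r$ is closed, bounded and $V$-stable, hence zero. By linear compactness, $H^r\subset F^0$ for large $r$. On the other hand, (3-6) and (4-2) show that
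$$H^r\cap I\not\subset F^0\quad\Longrightarrow\quad H^{2r-\ell}\cap I\not\subset F^0.$$
Iterating gives $H^{\ell+1}\cap I\subset F^0$. Therefore $(\operatorname{ad}E^1)^{\ell+2}$ maps every $G^r\cap I$ into $F^0$. By Proposition 4(c), applied $\ell+2$ times, these spaces lie in a fixed lattice. Since $G^r=E^r+(G^r\cap I)$, the first assertion follows.

Inside a lattice containing all tame families, consider flags $E^1=P_0\subset P_1\subset\dots\subset P_N$ with one-dimensional steps, in which a chosen member $P_p$ is a subalgebra. Attach weights
$$1=w_0\ge\dots\ge w_p\ge0\ge w_{p+1}\ge\dots\ge w_N\ge-1,$$
and let $G^r$ be the largest $P_i$ with $w_i\ge r$. Require (4-1), and require for $i\le p<j$ that
$$[P_i,P_j]\subset P_l\quad\text{for some }l\text{ with }w_l\ge w_i+w_j.$$
Such a family is tame, since $H^1\subset P_p$ by Proposition 5(a).

Conversely, every tame family is contained in one of these. Refine the chain $(H^r)_{-1<r\le1}$ to a flag with $P_p=H^0$, and put $w_i=\sup\{r\le1\mid P_i\subset H^r\}$.

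For a fixed flag and a fixed $p$, the allowed weights form a compact polytope. It is defined by inequalities of the forms $w_i\ge w_j$, $w_l\ge w_i+w_j$, $w_i\ge c$ and $w_i\le c$, with $c\in\frac1{4R}\mathbb Z\cap[-1,1]$. As $N$ is bounded, only finitely many polytopes occur. The volume is $\sum_{i\ge1}(w_i+1)$, so it attains its maximum at a rational point. ∎

**Proposition 7.** *There is an exhaustive and separated Lie filtration $(\mathfrak g^n)_{n\in\mathbb Z}$ of $\mathfrak g$ by lattices whose graded algebra $\Gamma$ has polynomial growth and contains a nonabelian minimal graded ideal $\mathfrak m$.*

*Proof.* Take $G$ of maximal volume, with jumps in $\frac1D\mathbb Z$ and $D\ge2$. Put $H_n=H^{n/D}$. By maximality $H_n=G^{n/D}$ for $-D<n\le D$. Use the elements of these spaces as letters of weight $n$, positive if $n\ge0$ and negative otherwise.

*The positive side.* Define
$$\mathfrak g^n=\{a\mid ua\in H_{\min(n+j,D)}\text{ for every word }u\text{ of any weight }j\},$$
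where the empty word is allowed. Then $\mathfrak g^n=H_n$ for $n\le D$, and $[H_j,\mathfrak g^n]\subset\mathfrak g^{j+n}$.

This is a Lie filtration. For $a\in\mathfrak g^n$ and $b\in\mathfrak g^{n'}$, the Leibniz rule writes $u[a,b]$ as a sum of elements of spaces $[\mathfrak g^p,\mathfrak g^q]$ with $p+q=n+n'+j$. Such a space lies in $\mathfrak g^{p+q}$ if $p\le D$ or $q\le D$, and in $H_D$ otherwise.

By Proposition 5(b), for $n\ge D$ and $a\in H_D$ we have
$$a\in\mathfrak g^{n+1}\iff[H_j,a]\subset\mathfrak g^{n+1+j}\ \text{ for }-D<j<0.\tag{4-3}$$
Choose $c$ with $F^c\subset H_D$ and $H_{1-D}\subset F^{-c}$. Induction with (4-3) gives $F^{cn}\subset\mathfrak g^n$ for $n\ge1$. The intersection of the $\mathfrak g^n$ is a bounded ideal, hence zero. Their union is an open subalgebra containing $L$, hence all of $\mathfrak g$.

*The negative side.* By Zorn's lemma, enlarge the terms of index $n\le-D$ until the Lie filtration is maximal among those with the given terms of index $n>-D$. For $n\ge1$ we then have
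$$F^{cn}\subset\mathfrak g^n\subset\mathfrak g^{-n}\subset(F^{-cn}:F^{cn}).$$
By Proposition 4(c), all terms are lattices and $\Gamma=\bigoplus\mathfrak g^n/\mathfrak g^{n+1}$ has polynomial growth.

*Ideals.* Every nonzero graded ideal $A$ of $\Gamma$ meets $\Gamma_{[-D,D)}$. If $A$ has a nonzero component of degree at least $D$, this follows by descent from (4-3). It remains to exclude the case that $A$ has highest degree $-n<-D$.

In that case take as letters the elements of all $\mathfrak g^j$, with weight $j$, and the elements of the preimage of $A_{-n}$ in $\mathfrak g^{-n}$, with weight $1-n$. Proposition 5 applies, because $A_{-n}$ is stable under $\Gamma_0$ and killed by $\Gamma_{>0}$. So these letters generate a strictly larger filtration with the same terms of index $>-D$. This contradicts maximality.

Next let $A$ be a nonzero abelian graded ideal of $\Gamma$ contained in $\operatorname{gr}I$. Let $\mathfrak g^{n+1/2}$ be the preimage of $A_n$ in $\mathfrak g^n$. This gives a Lie filtration indexed by $\frac12\mathbb Z$. The family $r\mapsto\mathfrak g^{\lceil2Dr\rceil/2}$ satisfies (4-1) and is tame. It has larger volume than $G$, because $A$ meets $\Gamma_{[-D,D)}$. So no such $A$ exists.

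Among the nonzero graded ideals of $\Gamma$ inside $\operatorname{gr}I$, choose one whose intersection with $\Gamma_{[-D,D)}$ has least dimension. The ideal $\mathfrak m$ generated by this intersection is minimal and nonabelian. ∎

## 5. From the graded degeneration back to the algebra

A minimal ideal need not be graded-simple. The following argument is a graded version of those of Block [1] and Guillemin [6].

**Proposition 8.** *The algebra $\mathfrak m$ is the Witt algebra, a loop algebra, or a finitely generated algebra whose grading is bounded on one side.*

*Proof.* By minimality $\mathfrak m=[\mathfrak m,\mathfrak m]$. I first show that $\mathfrak m$ is finitely generated as an ideal of itself.

Let $U_n$ be the standard filtration of $U(\Gamma)$. Fix a homogeneous $a\ne0$ in $\mathfrak m$, and let $J_n$ be the ideal of $\mathfrak m$ generated by $U_na$. For some $s$ we have $a\in[U_sa,U_sa]$. The Leibniz rule gives $J_n\subset J_{s+\lfloor n/2\rfloor}$, so $\mathfrak m=J_{2s}$. Now write $a$ as a sum of monomials of length $2s+1$ in finitely many homogeneous $b_i\in\mathfrak m$. An element of $U_{2s}$ leaves one factor untouched in every term of the Leibniz expansion. So the $b_i$ generate $\mathfrak m$ as an ideal.

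Hence $\mathfrak m$ has a maximal graded ideal $\mathfrak j$, and (M) applies to $S=\mathfrak m/\mathfrak j$. Let $\mathfrak n$ be the normalizer of $\mathfrak j$ in $\Gamma$. If $\mathfrak n=\Gamma$, then $\mathfrak j=0$ and we are done.

Otherwise put $\mathfrak j^0=\mathfrak m$ and $\mathfrak j^l=\{a\in\mathfrak m\mid U_{l-1}a\subset\mathfrak j\}$. These spaces form a Lie filtration with zero intersection. Send $a\in\mathfrak j^l$ to the polynomial map
$$x\longmapsto\tfrac1{l!}(\operatorname{ad}x)^la\bmod\mathfrak j.$$
This embeds $\mathfrak j^l/\mathfrak j^{l+1}$ into the homogeneous polynomial maps $\Gamma/\mathfrak n\to S$ of degree $l$. It preserves the $\mathbb Z$-grading and turns brackets into pointwise brackets.

Let $W\subset\Gamma/\mathfrak n$ be a nonzero finite-dimensional graded subspace. If $S$ is of type 2 or 3, take $\dim W=1$. The image of $\mathfrak j$ in $W^*\otimes S$ is a graded $S$-submodule, so it has the form $W'\otimes S$. By the definition of $\mathfrak n$, no nonzero vector of $W$ is annihilated by $W'$. Thus $W'=W^*$. Taking brackets, we find that $\operatorname{Sym}(W^*)\otimes S$ is a quotient of $\bigoplus\mathfrak j^l/\mathfrak j^{l+1}$.

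The components of $\mathfrak m$ are finite-dimensional. This excludes types 2 and 3. It also forces the degrees in $\Gamma/\mathfrak n$ to be all negative, with $S$ bounded below, or all positive, with $S$ bounded above. Polynomial growth bounds $\dim W$, so we may take $W=\Gamma/\mathfrak n$. Then
$$\bigoplus\mathfrak j^l/\mathfrak j^{l+1}=\operatorname{Sym}(W^*)\otimes S$$
is finitely generated and bounded on one side. The filtration is finite on each component of $\mathfrak m$, so the same holds for $\mathfrak m$. ∎

The next statement no longer assumes (3-1) or two-sidedness.

**Proposition 9.** *The algebra $L$ has a proper subalgebra of finite codimension.*

*Proof.* If $L$ is not two-sided, take $L_{>R}$ or $L_{<-R}$. Otherwise assume (3-1), and let $\mathfrak g,\Gamma,\mathfrak m$ be as above.

Choose $\bar h\in\mathfrak m_0$ whose image in $S$ is nonzero and ad-diagonalizable, and lift it to $h\in\mathfrak g^0$. The generalized eigenspaces of $\operatorname{ad}h$ on the finite-dimensional spaces $\mathfrak g^i/\mathfrak g^j$ define closed subspaces $\mathfrak g(\mu)$ with $[\mathfrak g(\mu),\mathfrak g(\nu)]\subset\mathfrak g(\mu+\nu)$. We have $\mathfrak g=\mathfrak g(0)\oplus\mathfrak g'$, where $\mathfrak g'\ne0$ is the closed sum of the $\mathfrak g(\mu)$ with $\mu\ne0$. Since $\bar h$ lies in the ideal $\mathfrak m$,
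$$\operatorname{gr}\mathfrak g(\mu)=\mathfrak m(\mu)\qquad(\mu\ne0).\tag{5-1}$$
The space $\mathfrak i=\mathfrak g'+[\mathfrak g',\mathfrak g']$ is an ideal of $\mathfrak g$. There are four cases.

**(Case A) $\mathfrak m$ is bounded below.** By (5-1), $\mathfrak i$ is a nonzero bounded ideal. This contradicts Proposition 4(a).

**(Case B) $\mathfrak m$ is bounded above.** By minimality, $\operatorname{gr}\mathfrak g'$ generates $\mathfrak m$. By Proposition 8, finitely many homogeneous elements of it suffice. Lift them to $a_1,\dots,a_s\in\mathfrak g'$.

For large $n$ we have $\mathfrak g'\cap\mathfrak g^n=0$. So, for still larger $n$, the space $\mathfrak g^n$ lies in $\mathfrak g(0)$ and commutes with the $a_i$. It then commutes with the subalgebra they generate, and with the projection of this subalgebra to $\mathfrak g'$. By (5-1) this projection is dense in $\mathfrak g'$. So the centralizer of $\mathfrak i$ is an open ideal. It does not contain $h$, again contradicting Proposition 4(a).

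**(Case C) $\mathfrak m$ is the Witt algebra.** Take a basis with $[e_i,e_j]=(j-i)e_{i+j}$ and $\deg e_1>0$, and let $\bar h=e_0$. By (5-1), for $n\ne0$ the space $\mathfrak g(n)$ is spanned by a lift $\tilde e_n$ of $e_n$. Hence
$$[\tilde e_i,\tilde e_j]=(j-i)\tilde e_{i+j}\qquad(i,\ j,\ i+j\ne0).$$
An element $x\in\mathfrak g(0)$ acts on each $\tilde e_n$ by a scalar. These relations force the scalar to have the form $n\lambda(x)$. The Jacobi identity, applied with $\tilde e_j$ for $j>|i|$, gives $\lambda([\tilde e_i,\tilde e_{-i}])=-2i$. Therefore
$$\tilde e_n\mapsto z^{n+1}\tfrac{d}{dz},\qquad x\mapsto\lambda(x)\,z\tfrac{d}{dz}$$
defines a nonzero continuous homomorphism $a\mapsto\pi(a)\frac{d}{dz}$ from $\mathfrak g$ to $\mathbb C((z))\frac{d}{dz}$. The restriction of $\pi$ to $L$ is nonzero and satisfies (3-2). This contradicts Proposition 1.

**(Case D) $\mathfrak m$ is a loop algebra.** The automorphism $\sigma$ preserves a Borel subalgebra of $\mathfrak s$ and a Cartan subalgebra in it [20, Theorem 7.5]. Let $\bar h$ be the half-sum of the positive coroots, and let $\lambda$ be its largest eigenvalue. Only finitely many $\mathfrak g(\mu)$ are nonzero. With root vectors $e,f$ of the highest root and its negative,
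$$\mathfrak m(\lambda)=e\,t^j\,\mathbb C[T^{\pm1}],\qquad\mathfrak m(-\lambda)=f\,t^{-j}\,\mathbb C[T^{\pm1}].$$
Here $[[e,f],e]=2e$, and $T=t^{\pm N}$ has positive degree.

The pair $(\mathfrak g(\lambda),\mathfrak g(-\lambda))$ is a Jordan pair under $[[a,y],b]$. I use the elementary facts of [11, §1]; compare the use of Jordan pairs in [12].

Lift $ft^{-j}$ to $y\in\mathfrak g(-\lambda)$. The map $Q_y:c\mapsto\frac12[[y,c],y]$ from $\mathfrak g(\lambda)$ to $\mathfrak g(-\lambda)$ is bijective on the graded level, hence bijective by completeness. So $\mathfrak g(\lambda)$ is a unital Jordan algebra under $ab=\frac12[[a,y],b]$, with graded algebra $\mathbb C[T^{\pm1}]$. A lift of $T$ is invertible for the same reason. Its integer powers span a dense associative subalgebra. Thus
$$\mathfrak g(\lambda)\cong\mathbb K=\mathbb C((T)).$$

Let $x\in\mathfrak g(0)$, put $\delta=\operatorname{ad}x$, and write $[x,y]=Q_yc$. The quadratic operator of the Jordan algebra is $U_a=Q_aQ_y$, so $[[a,Q_yc],b]=2abc$. It follows that $\delta(ab)=\delta(a)b+a\delta(b)+abc$. Hence $\delta+c$ is a continuous derivation of $\mathbb K$, and
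$$[x,b]=\alpha(x)\,b+\beta(x)\,\frac{db}{dT}\qquad(x\in\mathfrak g(0),\ b\in\mathbb K)\tag{5-2}$$
for linear maps $\alpha,\beta:\mathfrak g(0)\to\mathbb K$.

The algebra $\mathfrak s$ is obtained from $e$ by applying elements of negative eigenvalue. By (5-1) and completeness, there are therefore finitely many words $u_1,\dots,u_r$ in elements of the spaces $\mathfrak g(\mu)$, $\mu<0$, with $\mathfrak g'=\sum u_i\,\mathfrak g(\lambda)$. So every $b\in\mathfrak g$ can be written as
$$b=b_0+\sum u_ib_i,$$
with $b_0\in\mathfrak g(0)$ and $b_i\in\mathbb K$ depending $\mathbb C$-linearly on $b$.

Let $\pi:\mathfrak g\to\mathfrak g(\lambda)=\mathbb K$ be the projection. It annihilates $[\mathfrak g(\mu),\mathfrak g]$ for $\mu<0$. Writing $u^*$ for the antipode of $u$, we get
$$\pi([a,b])=-[b_0,\pi(a)]+\sum_{i=1}^r\big[(u_i^*a)_0,\,b_i\big].$$
By (5-2) this has the form (3-2). As $L$ is dense, $\pi|_L\ne0$. This contradicts Proposition 1. ∎

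## 6. The curve and its markings

Let $L$ be infinite-dimensional. By Proposition 9 and (C), it is dense in a Cartan algebra in some number $n$ of variables.

**Proposition 10.** *If $L$ is two-sided, then the set $\Sigma=\{j\mid L_j\ne0\}$ has bounded gaps and the dimensions of the $L_j$ are bounded.*

*Proof.* Let $\mathbb K$ be the fraction field of the ring of power series in $n$ variables. Then $L$ spans the $n$-dimensional space of vector fields over $\mathbb K$. For $b\ne0$, let $V_s(b)$ be the span of the elements $ub$, where $u$ is a word in $V$ of length at most $s$.

If $V_s(b)$ and $V_{s+1}(b)$ have the same $\mathbb K$-span, this span is $V$-stable and contains $L$. Thus $V_n(b)$ contains a $\mathbb K$-basis $b_1,\dots,b_n$. Similarly $\dim_{\mathbb C}V_n(b)>n$.

The equations $[b_i,a]=0$ express all first derivatives of the coefficients of $a$ linearly through these coefficients. So the common centralizer of the $b_i$ has dimension at most $n$ over $\mathbb C$. In particular $[V_n(b),V_n(b')]\ne0$ for all nonzero $b,b'$.

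Put $c=(2n+1)R$. For $i,j\in\Sigma$ it follows that $\Sigma$ meets $[i+j-2c,\,i+j+2c]$. Since $\Sigma$ contains elements greater than $2c$ and elements less than $-2c$, it has bounded gaps. Moreover, for $j\in\Sigma$ and any $i$,
$$\dim L_i\le n+n\dim L_{[i+j-c,\;i+j+c]}.$$
Now choose $j$ at bounded distance from $-i$. ∎

In particular a two-sided $L$ has Gelfand–Kirillov dimension one. The ring in the next proof is Razmyslov's [16]; it is also used in [15].

**Proposition 11.** *If $L$ has Gelfand–Kirillov dimension less than two, then $L\cong\operatorname{Vect}(X)$ for a smooth irreducible affine curve $X$.*

*Proof.* The graded algebra of $L$ for the Cartan filtration is a polynomial Cartan algebra, of Gelfand–Kirillov dimension $n$. Hence $n=1$ and $L\subset\mathbb C[[z]]\frac{d}{dz}$. For $\xi_1,\xi_2,\xi_3\in L$, a direct calculation gives
$$\sum_{\tau\in\mathfrak S_3}\operatorname{sgn}(\tau)\,\operatorname{ad}\xi_{\tau1}\operatorname{ad}\xi_{\tau2}\operatorname{ad}\xi_{\tau3}=-2\operatorname{Wr}(\xi_1,\xi_2,\xi_3),\tag{6-1}$$
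where the right side is multiplication by the Wronskian of the coefficients.

Let $A$ be the unital algebra generated by these Wronskians. By (6-1), it does not depend on the coordinate, it is stable under $L$, and it acts on $L$ through elements of $U(L)$. We have $A\ne\mathbb C$, since otherwise $\dim L\le3$. Two algebraically independent elements of $A$ would give quadratic growth. So $A$ has transcendence degree one.

Choose a nonconstant $a\in A$ and generators $\xi_i$ of $L$. The function field $\mathbb F=\mathbb C(a,\xi_i(a))$ is stable under $d/da$, and $L\subset\mathbb F\frac{d}{da}$. Hence $A\subset\mathbb F$, and $\mathbb F$ is the fraction field of $A$. Let $\overline X$ be its smooth projective model, and let $X$ be the set of points where all elements of $L$ are regular. The complement is finite and nonempty, and $A\subset\mathcal O(X)$.

At a point $P\notin X$, some $\xi\in L$ has order $1-j$ with $j\ge2$. Some $b\in A$ has order not divisible by $j$. Then $\xi^s(b)$ has a pole at $P$ for large $s$. A general linear combination of such functions has a pole at every point outside $X$.

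Thus $\mathcal O(X)$ is finite and birational over $A$, so $A$ contains a nonzero ideal of $\mathcal O(X)$. The largest $\mathcal O(X)$-submodule $M$ of $\operatorname{Vect}(X)$ inside $L$ is therefore nonzero.

For $\xi\in L$, the space $M+[\xi,M]$ is again such a submodule. So $M$ is an ideal, and $M=L$. The fields in $L$ have no common zero on $X$, since the fields vanishing at a point form a residually solvable algebra. Hence $L=\operatorname{Vect}(X)$. ∎

The points of $\overline X\setminus X$ are the markings.

**Proposition 12.** *Let $L=\operatorname{Vect}(X)$ be two-sided. There are nonzero real numbers $r_P$, one for each marking, with $\sum r_P=0$ and*
$$\operatorname{ord}_P(b)=r_P\,j+O(1)\qquad(0\ne b\in L_j),\tag{6-2}$$
*uniformly in $j$ and $b$.*

*Proof.* Fix a marking $P$, and let $b\in L_i$ and $b'\in L_j$ be nonzero. If their orders differ, then $[b,b']$ has order $\operatorname{ord}b+\operatorname{ord}b'-1$. If their orders agree, first replace $b'$ by $[\xi,b']$. Here $\xi$ is one of two fixed fields with distinct negative orders, chosen with $\operatorname{ord}\xi\ne\operatorname{ord}b'$. Passing to a homogeneous component, we obtain in either case a nonzero $b''$ of degree $i+j+O(1)$ with
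$$\operatorname{ord}_Pb''\le\operatorname{ord}_Pb+\operatorname{ord}_Pb'+O(1).\tag{6-3}$$

For bounded $i+j$, this bounds $\operatorname{ord}_Pb+\operatorname{ord}_Pb'$ from below at every marking. The sum of these numbers over the markings is at most $4-4g$, where $g$ is the genus. So each of them is bounded.

By Proposition 10 we can choose, for every $j$, a nonzero homogeneous element of degree $j+O(1)$. Let $f(j)$ be its order at $P$. We have shown that every such element has order $f(j)+O(1)$, and that $f(-j)=-f(j)+O(1)$. With (6-3) this gives $f(i+j)=f(i)+f(j)+O(1)$. Hence $f(j)=r_Pj+O(1)$ for a real number $r_P$.

The pole orders at $P$ are unbounded, so $r_P\ne0$. The sum of the orders at the markings is bounded above for both signs of $j$, so $\sum r_P=0$. ∎

Propositions 9 to 12 together give the result.

**Theorem 1.** *Let $L$ be a finitely generated simple complex Lie algebra with an almost grading of polynomial growth.*

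(A) *$L$ is finite-dimensional, or it is a dense subalgebra of one of the Cartan algebras $W_n,S_n,H_n,K_n$.*

(B) *If the grading is unbounded in both directions, then the components have bounded dimension, and $L$ is the Krichever–Novikov algebra of all meromorphic vector fields on a compact Riemann surface which are holomorphic outside a finite set of at least two markings.*

(C) *In the situation of (B), the grading satisfies (6-2). It divides the markings into the nonempty sets of in-points ($r_P>0$) and out-points ($r_P<0$).*

(D) *If $L$ is infinite-dimensional and has Gelfand–Kirillov dimension less than two, then $L$ is the algebra of vector fields on a smooth affine curve, whether or not it is two-sided.*

Conversely, every compact Riemann surface with at least two markings occurs in (B). The almost gradings are constructed in [10, 18]. For simplicity and finite generation see [19] and [2].

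## 7. Further remarks

Two-sidedness is what singles out curves. Let $Y$ be a smooth irreducible affine variety of dimension $n\ge1$. The algebra $\operatorname{Vect}(Y)$ is simple [19] and finitely generated [2]. Over a Noether normalization $\mathbb C[x_1,\dots,x_n]\subset\mathcal O(Y)$ it is a finitely generated projective module, hence free by the Quillen–Suslin theorem.

Choose a basis $\xi_i$, and let $L_j$ be spanned by the fields $p\,\xi_i$ with $p$ homogeneous of degree $j$. The Leibniz rule gives (2-1). So one-sided almost gradings of polynomial growth exist in every dimension. By Theorem 1, no two-sided one exists for $n\ge2$.

A growth condition is necessary, as the simple Kac–Moody algebras of hyperbolic type show. Finite generation is used in an essential way in Propositions 1 and 3. It is not needed in the graded case [14], and I have not been able to remove it here.

Part (D) answers the question of [15] for complex algebras with an almost grading of polynomial growth, but not for algebras without one. Non-simple algebras, such as current algebras and the subalgebras $\mathcal W^\alpha$ of [17], are not covered.
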